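\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\Hyp}{\mathbf{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Stability and instability of spherical soap bubble clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A cluster in $\R^3$ made of spherical pieces that obey Plateau's rules can be unstable, but every spherical Voronoi cluster in $\R^n$, $\Sph^n$ or $\Hyp^n$ is stable. This answers a question of Kusner.
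\end{abstract}

\maketitle

\section{Introduction}

\subsection{Kusner's question}

We answer the following question of Kusner \cite[Problem~3]{SM}. If the interfaces of a cluster in $\R^3$ are spherical and meet according to Plateau's rules, must the cluster be stable? Planes count as spheres. Stable means that the second variation of area is nonnegative for variations that preserve the volume of every region.

\begin{theorem}\label{t:unstable}
There is an unstable cluster in $\R^3$ whose interfaces are spherical and meet according to Plateau's rules. It has finitely many regions. All of them, including the exterior, are connected, and every bubble has positive pressure.
\end{theorem}

A cluster is \emph{spherical Voronoi} if, after stereographic projection to the sphere, each cell is the set where one of finitely many affine functions is largest, the functions being normalized to give equal surface tensions (Definition~\ref{d:voronoi}). Our example has this form locally but not globally. The global condition turns the answer around.

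\begin{theorem}\label{t:stable}
For $n\ge2$, every spherical Voronoi partition of $\R^n$, $\Sph^n$ or $\Hyp^n$ is stable. More generally, every Voronoi partition is stable for the tensions of Definition~\ref{d:voronoi}, whatever the number of its cells and the type of its singularities.
\end{theorem}

In 2002, Hutchings, Morgan, Ritor\'e and Ros \cite{HMRR} proved the double bubble theorem in $\R^3$ by showing that nonstandard competitors are unstable. Reichardt \cite{Rei} carried their argument to $\R^n$ in 2008. These proofs derive a contradiction from the presence of a nonspherical piece, so they give no information about a cluster that is spherical throughout.

In 2025, Milman and Neeman \cite{MN} proved that minimizers in $\R^n$ and $\Sph^n$ with at most $n+1$ cells are spherical Voronoi. Preprints from 2026 show that all standard bubbles in these spaces minimize, as do standard double bubbles in $\Hyp^n$ \cite{Wang,A1,A2,A3}. Standard bubbles have at most $n+2$ cells.

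For an arbitrary number of cells, the best result we know is that of Milman and Xu \cite{MX}. They prove stability, for $n\ge3$, of regular spherical Voronoi partitions that are \emph{M\"obius-flat}, meaning that a M\"obius map makes all the interfaces in $\Sph^n$ totally geodesic. Milman's survey \cite{Mil} presents this as a partial answer to Kusner's question. Theorem~\ref{t:stable} removes the hypotheses of M\"obius-flatness, regularity and $n\geq 3$. Theorem~\ref{t:unstable} shows that the Voronoi hypothesis cannot be removed.

In the plane, where equilibrium alone forces the interfaces to be circular, Weaire, Cox and Graner \cite{WCG} found that a ring of bubbles around a central one can buckle. Our example is a three-dimensional relative of theirs. The added difficulty is to keep every face spherical.

\subsection{The instability argument}

The method of \cite{HMRR,Rei} is to cut a cluster where a Killing field is tangent to it, move the pieces by different rigid motions, and combine the motions so that volume is preserved. The resulting field has second variation zero. This contradicts stability unless the pieces that were cut are spherical.

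Our setting resembles that exceptional case. If all the spheres of a cluster are centered on a mirror plane, then vertical translations and rotations about lines in the mirror are tangent to the cluster along the mirror. They can be recombined into many neutral variations, the skew fields of \cite{MN}. We build such a cluster as a shell of $24$ bubbles between two chambers of equal pressure. It lies in a family of spherical clusters $\Omega(\eta)$ in which the centers of the chamber walls leave the mirror. One of the neutral variations then acquires second variation $b\eta+o(\eta)$ with $b\ne0$, so one sign of $\eta$ is unstable.

The shell has six edges along which four sheets meet. We replace them by necklaces of small bubbles. Our variation moves each necklace rigidly, so this repair does not change the second variation.

\subsection{The stability argument}

Each space form is a convex quadric in $\R^{n+1}$, and a Voronoi partition is the trace on it of a decomposition into convex polyhedra. We apply Reilly's formula \cite{Reilly} to the flat walls \emph{inside} the quadric. For a single wall, this is how Kolesnikov and Milman \cite{KM} prove Colesanti's inequality \cite{Col}. The Bochner argument of \cite{MX}, in contrast, takes place on the cluster itself.

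To avoid solving equations on a singular complex, we write the formula so that it is linear in the convex function that defines the decomposition, and then smooth that function. The pointwise inequality needed afterwards is a case of Alexandrov's inequality for mixed discriminants; compare \cite{SvH}.

\section{Voronoi partitions}

Write $x=(x_0,x')\in\R^{n+1}$. According as $\epsilon=1,0,-1$, let
\[
q=\tfrac12(|x'|^2+x_0^2-1),\qquad q=\tfrac12|x'|^2-x_0,\qquad q=\tfrac12(|x'|^2-x_0^2+1),
\]
and let $\xi=x$, $-e_0$, $-x$, respectively. In the last case we take $x_0>0$. The quadric $M=\{q=0\}$ bounds the convex set $\{q<0\}$. With the metric $\ip{\cdot}{\cdot}=D^2q|_{TM}$ it is $\Sph^n$, $\R^n$ or $\Hyp^n$, and its volume measure is $\mathcal H^n/|Dq|$. Here $D$ is the flat derivative of $\R^{n+1}$, and $\nabla$ will denote the derivative of $M$. For tangent fields $X,Y$,
\begin{equation}\label{e:gauss}
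dq(\xi)=1,\qquad D_X\xi=\epsilon X,\qquad D_XY=\nabla_XY-\ip XY\xi .
\end{equation}

An affine function $\ell$ therefore has Hessian $-d\ell(\xi)\ip{\cdot}{\cdot}$ on $M$. If the hyperplane $\{\ell=0\}$ crosses $M$, then the section is a generalized sphere. On it,
\begin{equation}\label{e:sigma}
\sigma=|\nabla\ell|\quad\text{and}\quad k=-d\ell(\xi)/\sigma
\end{equation}
are constant, and the unit normal $N=\nabla\ell/\sigma$ satisfies $\nabla_XN=kX$.

\begin{definition}\label{d:voronoi}
Let $\psi=\max_i\ell_i$, for finitely many distinct affine functions $\ell_i$, and let $P_i$ be the open polyhedron on which $\ell_i$ is the only maximum. The cells $\Omega_i=P_i\cap M$ form a \emph{Voronoi partition}. A \emph{wall} is an $n$-dimensional face $\bar P_i\cap\bar P_j$, and the \emph{interface} $\Sigma_{ij}$ is the trace on $M$ of its relative interior; a single point of tangency is ignored. The \emph{tension} $\sigma_{ij}$, curvature $k_{ij}$ and normal $N_{ij}$ of $\Sigma_{ij}$ are those of $\ell=\ell_j-\ell_i$. The \emph{pressure} of $\Omega_i$ is the constant $p_i=(n-1)(d\ell_i(\xi)-\epsilon\ell_i)$, so that
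\begin{equation}\label{e:laplace}
(n-1)\sigma_{ij}k_{ij}=p_i-p_j .
\end{equation}
The partition is \emph{spherical Voronoi} if all its interfaces have tension $1$.
\end{definition}

Stereographic projection carries affine functions to affine functions, up to a common positive factor, and it preserves tensions. So this agrees with the definition in \cite{MN,Mil}. On $\Sph^n$, the function $m(p)=c\cdot p-t$ has $\sigma^2=\|m\|^2$, where
\[
\|m\|^2=|c|^2-t^2 .
\]

\begin{lemma}\label{l:plateau}
Suppose that near $p\in\Sph^3$ a partition is the Voronoi partition of $m_1,\dots,m_s$. If these functions agree at $p$ and $\|m_i-m_j\|=1$ for $i\ne j$, then the partition obeys Plateau's rules near $p$.
\end{lemma}

\begin{proof}
The gradients $\nabla m_i(p)$ are the vertices of a regular simplex with unit edges. Hence $s\le4$, and the differences $m_i-m_s$ are part of a coordinate system near $p$. For $s=2,3,4$ we obtain a single sheet, three sheets at $120$ degrees, or a tetrahedral vertex.
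\end{proof}

\section{Second variation}

Let $Z$ be a smooth, compactly supported vector field on $M$, with flow $\Phi_t$. Call $Z$ \emph{volume-preserving} if $\int_{\Omega_i}\dv Z=0$ for every $i$. Put
\[
E(t)=\sum_{i<j}\sigma_{ij}|\Phi_t\Sigma_{ij}|-\sum_ip_i|\Phi_t\Omega_i|,\qquad Q(Z)=E''(0),
\]
where areas and volumes are measured in a bounded neighborhood of $\supp Z$. The partition is \emph{stable} if $Q(Z)\ge0$ for all volume-preserving $Z$. This is the usual definition \cite{HMRR,MN,MX}. We write $Q_\psi$ when the dependence on $\psi$ matters.

Call a partition \emph{transverse} if near each point of $\supp Z$ it is a Voronoi partition whose polyhedral faces all meet $M$ transversally. Let $\nu$ be the outward conormal of an interface along its boundary. Almost every point of this boundary lies on an $(n-2)$-dimensional junction. Orient the normals of the interfaces there so that they turn in the same direction around the junction. Then $\sum\sigma N$ is a telescoping sum of gradients, and each $\nu$ comes from the corresponding $N$ by the same quarter turn. Thus
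\begin{equation}\label{e:balance}
\sum\sigma N=0,\qquad \sum\sigma\nu=0,\qquad \nu\wedge N\text{ is the same for all sheets.}
\end{equation}

\begin{lemma}\label{l:second}
For a transverse partition, $E'(0)=0$. With $f=\ip ZN$,
\begin{equation}\label{e:Q}
Q(Z)=\sum_{i<j}\sigma_{ij}\Big[\int_{\Sigma_{ij}}\big(|\nabla f|^2-(n-1)(k^2+\epsilon)f^2\big)-\int_{\partial\Sigma_{ij}}kf\ip Z\nu\Big].
\end{equation}
Along a triple junction with unit tensions, the boundary integrand $kf\ip Z\nu$ may be replaced by $\bar kf^2$, where $\bar k_{ij}=(k_{il}+k_{jl})/\sqrt3$ and $l$ is the third cell.
\end{lemma}

\begin{proof}
Let $H_t$ be the sum of the principal curvatures of $\Phi_t\Sigma_{ij}$. Then
\[
E'(t)=\sum\int(\sigma H_t-p_i+p_j)\ip Z{N_t}+\sum\sigma\int_\partial\ip Z{\nu_t},
\]
which vanishes at $t=0$ by \eqref{e:laplace} and \eqref{e:balance}. Only $H_t$ and $\nu_t$ need to be differentiated. We have $\dot H=-\Delta f-(n-1)(k^2+\epsilon)f$.

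The component of $\dot\nu$ along a vector $e$ tangent to the junction is $-\ip\nu{\nabla_eZ}$, and these components cancel by \eqref{e:balance}. The remaining component is $\ip{\dot\nu}N=\ip{\nabla_\nu Z}N=\partial_\nu f-k\ip Z\nu$. Integration by parts gives \eqref{e:Q}.

At a triple junction with unit tensions, $\nu_{ij}=(N_{il}+N_{jl})/\sqrt3$. Number the sheets cyclically. Since $f_1+f_2+f_3=0$, the cyclic sums of $k_1f_1(f_2-f_3)$ and of $f_1^2(k_2-k_3)$ are equal.
\end{proof}

\begin{lemma}\label{l:continuity}
Fix $Z$, and let $\psi_h=\psi(\cdot-h)$. Then $Q_{\psi_h}(Z)\to Q_\psi(Z)$ as $h\to0$. Moreover, $Q_{|\ell|}(Z)$ is bounded as $\ell$ ranges over a bounded set of nonconstant affine functions.
\end{lemma}

\begin{proof}
Differentiating the Jacobians of $\Phi_t$ twice gives
\[
Q=\sum\sigma_{ij}\int_{\Sigma_{ij}}J_1(x,N)-\sum p_i\int_{\Omega_i}J_2(x),
\]
where $J_1,J_2$ are continuous, compactly supported, and depend only on $Z$. This gives the bound.

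Under translation, the pressures are continuous and the cells are continuous in $L^1_{\rm loc}$. If the hyperplane of a wall crosses $M$, its section varies smoothly, and the boundary of the wall meets that section in a null set. Dominated convergence then applies. Otherwise the area of the section inside $\supp Z$ tends to zero.
\end{proof}

\section{A shell of bubbles}\label{s:shell}

\subsection{The family $\Omega(\eta)$}

Let $c_v\in\R^3$ be the $24$ vertices of a snub cube with unit edges, centered at the origin. We use only the following facts about it.
\begin{itemize}
\item The vertices lie on a sphere of radius $r=1.34\ldots>1$.
\item The faces are equilateral triangles and six squares, and each vertex lies on exactly one square.
\item Two distinct squares are joined by an edge if and only if they are not opposite.
\end{itemize}
The squares are the faces nearest to the origin, at distance $d=\sqrt{r^2-1/2}$. Hence $g(u)=\max_vc_v\cdot u$ is at least $d$ for unit vectors $u$. Let $u_S$ be the outer unit normal of the square $S$.

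Write points of $\Sph^3$ as $(x,y)=(u\cos\alpha,\sin\alpha)\in\R^3\times\R$, and call $\{y=0\}$ the \emph{mirror}. Let $\eta$ be small, of either sign, and put
\[
t=\sqrt{r^2-1+\eta^2},\qquad m_v=c_v\cdot x-t,\qquad m_\pm=\pm\eta y .
\]
Then $|\eta|<t<d$ and $\|m_v-m_\pm\|=1$. Also $\|m_v-m_{v'}\|=1$ whenever $vv'$ is an edge.

Define $\Omega(\eta)$ on $\{y\ge0\}$ to be the Voronoi partition of the $m_v$ and $m_+$. Define it on $\{y\le0\}$ using the $m_v$ and $m_-$. On the mirror we have $\max m_v\ge d-t>0=m_\pm$, so the two halves fit together smoothly.

Explicitly, $\Omega_\pm=\{\pm\alpha>\alpha(u)\}$, where $\alpha(u)$ is the unique solution in $(0,\pi/2)$ of
\[
g(u)\cos\alpha-\eta\sin\alpha=t .
\]
The cell $\Omega_v$ is the part of the shell $\{|\alpha|<\alpha(u)\}$ where $u$ lies in the normal cone of the vertex $v$. The smallest value of $\alpha(u)$ is $\alpha_*=\alpha(u_S)$.

The partition is transverse, has unit tensions, and depends continuously on $\eta$. By Lemma~\ref{l:plateau} it obeys Plateau's rules, except along the six arcs
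\[
\Gamma_S=\{\gamma_S(\alpha):|\alpha|\le\alpha_*\},\qquad\gamma_S(\alpha)=(u_S\cos\alpha,\sin\alpha),
\]
where the four cells of a square meet. For $\eta>0$ it is the Voronoi partition of all $26$ functions. For $\eta<0$ it is not, because then $m_->m_+$ on $\Omega_+$.

\subsection{Necklaces}

\begin{proposition}\label{p:necklace}
Fix a small $\eta$ and a neighborhood $O$ of the six arcs $\Gamma_S$. We can alter $\Omega(\eta)$ in a compact subset of $O$, adding finitely many cells there, so that the new partition $\Omega'$ has spherical interfaces, obeys Plateau's rules, and has connected cells.
\end{proposition}

\begin{proof}
Fix a square $S$ and write $\gamma=\gamma_S$. For $v\in S$ we have
\[
m_v=\bar m+b_v\cdot x,\qquad\bar m=d\,u_S\cdot x-t,
\]
where the $b_v\perp u_S$ form a square centered at $0$ and $|b_v|^2=1/2$. For $0<\rho<\pi$ put
\[
e_{\alpha,\rho}(p)=\frac{\gamma(\alpha)\cdot p-\cos\rho}{\sqrt2\,\sin\rho}.
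\]
This function is positive exactly on the ball of radius $\rho$ about $\gamma(\alpha)$. It satisfies $\|e_{\alpha,\rho}\|^2=1/2$ and $\|\bar m+e_{\alpha,\rho}-m_v\|=1$ for $v\in S$. Moreover,
\begin{equation}\label{e:orth}
\|e_{\alpha,\rho}-e_{\alpha',\rho'}\|=1\iff\cos(\alpha-\alpha')=\cos\rho\cos\rho'.
\end{equation}
The function $e_+=m_+-\bar m$ has $\|e_+\|^2=\eta^2+d^2-t^2=1/2$. Along $\gamma$ it is negative on $[0,\alpha_*)$ and positive on $(\alpha_*,\pi/2]$. So $e_+=e_{\alpha_*+\rho_+,\rho_+}$ for some $\rho_+\in(0,\pi)$.

\smallskip\noindent$\bullet$ \emph{The beads.}
Let $s=\arccos(\cos^2\rho)=\sqrt2\rho+O(\rho^3)$. For each large integer $L$, the intermediate value theorem gives $\rho\in(0,2\alpha_*/L)$ such that
\begin{equation}\label{e:close}
Ls=\alpha_*+\rho_+-\arccos(\cos\rho_+\cos\rho)=\alpha_*+O(\rho^2).
\end{equation}
For $|j|\le L$ put $e_j=e_{js,\rho}$ and $m_j=\bar m+e_j$, and let $D_j$ be the closed ball $\{e_j\ge0\}$. By \eqref{e:orth} and \eqref{e:close},
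\[
\|m_j-m_{j+1}\|=\|m_L-m_+\|=\|m_{-L}-m_-\|=1 .
\]
Do this for all six squares, and add the functions $m_j$ to both lists that define $\Omega(\eta)$. Call the resulting partition $\Omega'$. It is again symmetric in the mirror.

If $m_j$ is maximal at a point, then $m_j\ge\bar m$ there, so the point lies in $D_j$. For large $L$ the balls $D_j$ lie in $O$, and balls that belong to different squares are disjoint. On the balls of $S$, the maximum of the $m_v$ is attained only by vertices of $S$.

\smallskip\noindent$\bullet$ \emph{Plateau's rules.}
By Lemma~\ref{l:plateau} and symmetry, it suffices to show that two functions which are both maximal at a point of $\{y\ge0\}$ have difference of norm $1$. We rule out the other pairs.

Since $s>\rho$, balls $D_j$ with nonconsecutive indices are disjoint, and $D_j\subset\{y<0\}$ for $j<0$. Where $m_+$ is maximal we have $e_+\ge0$. By \eqref{e:close}, $(L-1)s+\rho<\alpha_*$. So for $0\le j<L$ the arc $\gamma\cap D_j$ lies in the ball $\{e_+<0\}$. Both balls are centered on $\gamma$, and hence $D_j\subset\{e_+<0\}$.

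It remains to consider two vertices that are not joined by an edge. They can both maximize $c_v\cdot x$ only if $x=0$, or if they are opposite corners of a square $S$ and the point is $\gamma_S(\alpha)$ with $0\le\alpha<\pi/2$. In the first case $m_+$ is larger. In the second case both functions equal $\bar m$. But $s<2\rho$ and $Ls+\rho>\alpha_*$, so one of the $e_j$ or $e_+$ is positive at the point, and $\bar m$ is not maximal.

\smallskip\noindent$\bullet$ \emph{Connectedness.}
The cell of $m_j$ is cut out by the inequalities that compare it with the four $m_v$, $v\in S$, and with its two neighbors in the chain $m_-,m_{-L},\dots,m_L,m_+$. Each of these six differences is positive at $\gamma(js)$ and negative at the antipodal point. For the pair $m_L,m_+$ this uses $e_+(\gamma(Ls))=O(\rho^2)$. So the cell is star-shaped about $\gamma(js)$.

From a point of $\Omega'_+$, increase $\alpha$ with $u$ fixed. The path stays in $\Omega_+$, so it could leave $\Omega'_+$ only at a point of some $D_L$ where $e_+=e_L$. At such a point $\partial_\alpha e_+$ is bounded below by a positive constant. On the other hand $\alpha\ge\alpha_*$ there, so
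\[
\partial_\alpha e_L=\frac{\sin(Ls-\alpha)+(1-u\cdot u_S)\sin\alpha\cos Ls}{\sqrt2\sin\rho}\le O(\rho).
\]
Thus $e_+-e_L$ is increasing, and the path reaches the pole within $\Omega'_+$. The cell $\Omega'_-$ is symmetric.

From a point of $\Omega'_v$ with $v\in S$, move $u$ along the great circle to $c_v/r$, with $\alpha$ fixed. The function $m_v$ increases, and the path stays in $\Omega_v$. For fixed $\alpha$, each $m_j$ is an increasing function of $u\cdot u_S$. Where the path meets $D_j$, we have $u=u_S\cos\vartheta+b\sin\vartheta$, with $0<\vartheta=O(\rho)$ and a unit vector $b\perp u_S$ such that $b\cdot b_v\ge1/2$. The derivative of $u\cdot u_S$ there has the sign of $d\sin\vartheta-b\cdot b_v\cos\vartheta$, which is negative. So $m_v-m_j$ is increasing there, and the path stays in $\Omega'_v$. It ends on the arc $\{u=c_v/r\}\cap\Omega_v$, which is connected and misses all the balls.
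\end{proof}

\section{Instability}

Choose a vertex $v_0$, and project stereographically to $\R^3$ from the point $p_\infty=(c_{v_0}/r,0)$. Then $\Omega_{v_0}$ becomes the exterior, and the mirror becomes the plane $z=0$ in coordinates $X=(X',z)$. After multiplication by $(1+|X|^2)/2$, our functions become
\[
m_v=\tfrac12\kappa_v|X|^2+B_v\cdot X'+C_v,\qquad m_\pm=\pm\eta z .
\]

For an affine function $\phi=\phi_0+\phi_1\cdot X'$, the field $Y=\phi\,e_z-z\nabla\phi$ is a Killing field, and
\begin{equation}\label{e:killing}
Y\cdot\nabla m_v=(\kappa_v\phi_0-\phi_1\cdot B_v)\,z,\qquad Y\cdot\nabla m_\pm=\pm\eta\phi .
\end{equation}
When $\eta=0$, all these fields are tangent to the cluster along the mirror. We will move the six arcs by six different fields of this kind.

\begin{lemma}\label{l:killing}
For each square $S$ there is an affine function $\phi_S$, depending continuously on $\eta$, whose Killing field $Y_S$ satisfies $Y_S\cdot\nabla m_v=z$ for all $v\in S$.
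\end{lemma}

\begin{proof}
The four functions $m_v$ span the three-dimensional space of functions $\lambda\bar m+b\cdot x$ with $b\perp u_S$. On it, $\|\cdot\|^2=\lambda^2(\frac12-\eta^2)+|b|^2$ is positive definite. The constants on $\R^3$ have norm zero, so this space contains no nonzero constant. Hence $(\kappa,B)$ are linear coordinates on it. The functional $\lambda$ equals $1$ on each $m_v$, and we write it as $\kappa\phi_0-\phi_1\cdot B$.
\end{proof}

\begin{proposition}\label{p:sign}
There is a number $b\ne0$ with the following property. For all small $\eta$, the cluster $\Omega(\eta)$ has a volume-preserving field $Z_\eta$ that is a Killing field near each $\Gamma_S$, and $Q(Z_\eta)=b\eta+o(\eta)$.
\end{proposition}

\begin{proof}
Take cutoff functions $\chi_S$ that are even in $z$ and independent of $\eta$, have disjoint compact supports, and equal $1$ near $\Gamma_S$. Given $a=(a_S)\in\R^6$, put $a_v=a_S$ for $v\in S$, and let
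\[
h_v=a_vz,\qquad h_\pm=\pm\eta\sum_Sa_S\chi_S\phi_S .
\]
We want a field $Z$ such that
\begin{equation}\label{e:field}
Z\cdot N_{ij}=h_j-h_i\quad\text{on every interface }\Sigma_{ij}.
\end{equation}
Near $\Gamma_S$, the field $a_SY_S$ solves \eqref{e:field}, by \eqref{e:killing}. Near any other point, the differences of the maximal functions have independent gradients, so \eqref{e:field} has a smooth local solution. A partition of unity gives a compactly supported solution $Z$ that equals $a_SY_S$ near each $\Gamma_S$.

\smallskip\noindent$\bullet$ \emph{Volumes.}
The normal velocity is odd under reflection in the mirror. So the volume of each $\Omega_v$ is preserved, and the volumes of $\Omega_\pm$ change at opposite rates $\pm\Lambda_\eta(a)$. The linear form $\Lambda_\eta$ is continuous in $\eta$, and
\[
\Lambda_0(a)=\sum_S\lambda_Sa_S,\qquad\lambda_S=\sum_{v\in S}\int_{\Sigma_{v+}}z>0 .
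\]

\smallskip\noindent$\bullet$ \emph{Second variation.}
The four interfaces along $\Gamma_S$ have $f=0$. So Lemma~\ref{l:second} gives $Q(Z)=\sum Q_{ij}(f,f)$, summed over the other interfaces, where
\[
Q_{ij}(f,\tilde f)=\int_{\Sigma_{ij}}(\nabla f\cdot\nabla\tilde f-2k^2f\tilde f)-\int_{\partial\Sigma_{ij}}\bar kf\tilde f .
\]
The vertical component of $N_{ij}$ is $k_{ij}z+\zeta_{ij}$, where $\zeta_{vv'}=0$ and $\zeta_{v\pm}=\pm\eta$. Hence $\Delta z+2k^2z=-2k\zeta$ on $\Sigma_{ij}$. On its boundary, $\partial_\nu z=\bar kz+\bar\zeta$, where $\bar\zeta_{ij}=(\zeta_{il}+\zeta_{jl})/\sqrt3$. Integrating by parts,
\begin{equation}\label{e:Qz}
Q_{ij}(z,\tilde f)=\int_{\Sigma_{ij}}2k\zeta\tilde f+\int_{\partial\Sigma_{ij}}\bar\zeta\tilde f .
\end{equation}
This is $\eta$ times a quantity that is continuous in $\eta$. Since $h_\pm=O(\eta)$, the terms of $Q(Z)$ that involve $h_\pm$ are $O(\eta^2)$.

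Let $E_{vv'}$ be the junction of $\Omega_v$, $\Omega_{v'}$ and $\Omega_+$. By \eqref{e:Qz} and reflection, $Q_{vv'}(z,z)=\frac{4\eta}{\sqrt3}\int_{E_{vv'}}z$. The interfaces $\Sigma_{v\pm}$ contribute multiples of $a_v^2$. Therefore $Q(Z)=\eta\,\mathcal B(a)+o(\eta)$, uniformly for bounded $a$, where
\[
\mathcal B(a)=\frac4{\sqrt3}\sum_{\text{edges }vv'}(a_v-a_{v'})^2\int_{E_{vv'}}z+\sum_v\beta_va_v^2 .
\]
Here the $\beta_v$ are constants, and the integrals are taken at $\eta=0$. They are positive. So an off-diagonal entry $\mathcal B_{SS'}$ is zero if $S$ and $S'$ are opposite, and negative otherwise.

\smallskip\noindent$\bullet$ \emph{Choice of $a$.}
Suppose that $\mathcal B$ vanishes on $\ker\Lambda_0$. Then $\mathcal B$ is the product of $\Lambda_0$ and another linear form, so there are numbers $\mu_S$ with $\mathcal B_{SS'}=\lambda_S\lambda_{S'}(\mu_S+\mu_{S'})$. Take two distinct squares that are not opposite, together with their opposites. The sum of these four $\mu$'s is zero when they are grouped in opposite pairs, and negative when they are grouped in adjacent pairs. This is impossible.

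So we can choose $a\in\ker\Lambda_0$ with $b=\mathcal B(a)\ne0$, and then $a_\eta\in\ker\Lambda_\eta$ with $a_\eta\to a$. The fields built from $a_\eta$ have the required properties.
\end{proof}

\section{Reilly formula lemmas}

We turn to Theorem~\ref{t:stable}. Fix a field $Z$ on $M$. Choose a smooth, compact, strictly convex body $K\subset\{q\le0\}$ whose boundary agrees with $M$ near $\supp Z$. Change $q$ away from $\supp Z$ so that it is a defining function of $K$, and extend $Z$ by zero to $\partial K$.

In this section, components refer to orthonormal coordinates of $\R^{n+1}$, and repeated indices are summed. Let $\omega=(\omega_{ac})$ be a smooth field of antisymmetric matrices on $K$, and put $(\dv\omega)_c=\partial_a\omega_{ac}$. We say that $\omega$ \emph{extends} $Z$ if $\omega_{ac}\partial_aq=Z_c$ on $\partial K$. Extensions exist: take $\xi\wedge Z$ on the boundary, and continue it smoothly.

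For a convex function $\psi$, let $A=D^2\psi$. This is a nonnegative matrix-valued measure. Define
\[
I_\psi(\omega)=\int_KA_{cd}\,\big(\partial_a\omega_{ac}\,\partial_b\omega_{bd}-\partial_a\omega_{bc}\,\partial_b\omega_{ad}\big).
\]
The bracket equals $\partial_aW_{acd}$, where
\[
W_{acd}=\omega_{ac}\,\partial_b\omega_{bd}-\omega_{bc}\,\partial_b\omega_{ad}.
\]
The distribution $\partial_aA_{cd}$ is symmetric in all three indices and $\omega$ is antisymmetric, so $W_{acd}\,\partial_aA_{cd}=0$. Hence
\begin{equation}\label{e:reilly}
I_\psi(\omega)=\int_{\partial K}A_{cd}W_{acd}\,\partial_aq\,\frac{d\mathcal H^n}{|Dq|}.
\end{equation}
This holds for smooth $\psi$. It also holds for piecewise affine $\psi$ whose faces are transverse to $\partial K$, as one sees by inserting a cutoff function of $q$ and letting it tend to $1$.

\subsection{The boundary term}

\begin{lemma}\label{l:boundary}
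Let $\psi$ be a maximum of finitely many affine functions, with all faces transverse to $\partial K$. If $\omega$ extends $Z$, then $I_\psi(\omega)\ge-Q_\psi(Z)$.
\end{lemma}

\begin{proof}
Consider one wall, with $\ell=\ell_j-\ell_i$. On it, $A=d\ell\otimes d\ell\;\mathcal H^n/|D\ell|$. Let $U_a=\omega_{ac}\partial_c\ell$, a vector field with $d\ell(U)\equiv0$. The wall contributes to \eqref{e:reilly} the integral of
\[
J=dq(U)\dv U-dq(D_UU)
\]
over its trace on $\partial K$. On $M$, the coarea formula shows that the measure in this integral is $1/\sigma$ times the area measure of $\Sigma_{ij}$.

Away from $\supp Z$, the field $U$ is tangent to $\partial K$. There $J=D^2q(U,U)\ge0$, by convexity.

Near $\supp Z$, put $\hat\xi=\xi+kN$. This vector is tangent to the wall, and $dq(\hat\xi)=1$. Decompose $U=\beta\hat\xi+\tau$ along $\Sigma_{ij}$, with $\tau$ tangent to $\Sigma_{ij}$. Then $\beta=dq(U)=d\ell(Z)=\sigma f$. For $X$ tangent to $\Sigma_{ij}$, \eqref{e:gauss} gives
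\[
D_XU=\big(X\beta-\ip X\tau\big)\hat\xi+(k^2+\epsilon)\beta X+\nabla^\Sigma_X\tau .
\]
The two terms of $J$ that contain $D_{\hat\xi}U$ cancel, and we are left with
\begin{align*}
J&=(n-1)(k^2+\epsilon)\beta^2+\beta\dv_\Sigma\tau-\ip\tau{\nabla\beta}+|\tau|^2\\
&=|\tau-\nabla\beta|^2-|\nabla\beta|^2+(n-1)(k^2+\epsilon)\beta^2+\dv_\Sigma(\beta\tau).
\end{align*}
So the contribution of the wall is at least
\[
-\sigma\int_{\Sigma_{ij}}\big(|\nabla f|^2-(n-1)(k^2+\epsilon)f^2\big)+\int_{\partial\Sigma_{ij}}f\ip\tau\nu .
\]

Along $M$ we can write $\omega=\xi\wedge Z+\theta$, with $\theta$ tangent to $M$. Regard $\theta$ as a $2$-form on $M$. Since $d\ell(\xi)=-\sigma k$, we obtain
\[
\ip\tau\nu=\sigma k\ip Z\nu+\sigma\,\theta(\nu,N).
\]
At a junction, $\theta(\nu,N)$ is the same for all sheets and $\sum\sigma f=0$, by \eqref{e:balance}. The terms with $\theta$ therefore cancel in the sum over the walls. What remains is $-Q_\psi(Z)$, by \eqref{e:Q}.
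\end{proof}

\subsection{The interior term}

For the next two lemmas, $\psi$ is smooth and $A$ is positive definite on $K$. Put
\[
\hat A\omega=A\omega+\omega A,\qquad T=A_{cd}\,\partial_a\omega_{bc}\,\partial_b\omega_{ad},
\]
so that $I_\psi(\omega)=\int_K\big(A(\dv\omega,\dv\omega)-T\big)$. The operator $\hat A$ is symmetric and positive definite on antisymmetric matrices, which we identify with $2$-forms.

\begin{lemma}\label{l:algebra}
There are constants $c,C>0$, depending on $A$, such that $T+C|d(\hat A\omega)|^2\ge c|D\omega|^2$ on $K$.
\end{lemma}

\begin{proof}
The derivatives of $A$ cancel in $d(\hat A\omega)$, since $\partial_aA_{cd}$ is symmetric. So $d(\hat A\omega)$ is a linear function of $D\omega$. By compactness, it suffices to show that $T$ is positive definite on the kernel of this function at each point.

Diagonalize $A$ at the point, with eigenvalues $s_a>0$. The components of $D\omega$ with a repeated index contribute $\sum_{a\ne c}s_c(\partial_a\omega_{ac})^2$ to $T$. For three distinct indices put $x=\partial_a\omega_{bc}$, $y=\partial_b\omega_{ca}$, $z=\partial_c\omega_{ab}$. These components contribute $-2F(x,y,z)$, where
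\[
F=s_cxy+s_ayz+s_bzx .
\]
The equation $d(\hat A\omega)_{abc}=0$ reads
\[
(s_b+s_c)x+(s_c+s_a)y+(s_a+s_b)z=0,
\]
which says that $(x,y,z)$ is $F$-orthogonal to $(1,1,1)$. The form $F$ has trace zero and positive determinant, so its signature is $(+,-,-)$. Also $F(1,1,1)>0$. Hence $F$ is negative definite on that plane.
\end{proof}

\begin{lemma}\label{l:solve}
If $\omega_0$ extends $Z$, then there is an extension $\omega$ of $Z$ with $\dv\omega=\dv\omega_0$ and $d(\hat A\omega)=0$. In particular,
\[
I_\psi(\omega)\le\int_KA(\dv\omega_0,\dv\omega_0).
\]
\end{lemma}

\begin{proof}
Let $\iota$ denote contraction with the unit normal of $\partial K$, and let $V$ be the space of $2$-forms in $H^1(K)$ with $\iota\omega=0$. For smooth $\omega\in V$, the columns of $\omega$ are tangent to $\partial K$. The integrand in \eqref{e:reilly} is then $A_{cd}\,\omega_{ac}\omega_{bd}\,\partial_a\partial_bq\ge0$. So $\int T\le\int A(\dv\omega,\dv\omega)$.

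Smooth forms are dense in $V$, and $V$ contains no nonzero constant. With Lemma~\ref{l:algebra}, it follows that
\[
\int_K|\dv\omega|^2+|d(\hat A\omega)|^2\ge c'\|\omega\|_{H^1}^2\qquad\text{for }\omega\in V.
\]
Therefore $\int_K|\dv\omega-\dv\omega_0|^2+|d(\hat A\omega)|^2$ has a minimizer $\omega$ in $\omega_0+V$. This is a coercive problem with smooth coefficients. In a frame adapted to $\partial K$, its boundary condition fixes some components and leaves the others free. The standard difference quotient argument shows that $\omega$ is smooth up to the boundary; see \cite[Ch.~6--7]{Morrey}.

Put $r_1=\dv\omega-\dv\omega_0$ and $r_2=d(\hat A\omega)$. Then
\begin{equation}\label{e:EL}
\int_Kr_1\cdot\dv\omega'+r_2\cdot d(\hat A\omega')=0\qquad\text{for all }\omega'\in V.
\end{equation}
Integration by parts gives the natural boundary condition $\int_{\partial K}\iota r_2\cdot\hat A\omega'=0$. We may take $\omega'=\iota r_2$ on $\partial K$, so $\iota r_2=0$.

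It follows that $\omega'=\dv r_2$ lies in $V$, and it is divergence-free. With this choice, \eqref{e:EL} becomes $\int\omega'\cdot\hat A\omega'=0$. So $\dv r_2=0$, and hence $\int|r_2|^2=\int r_2\cdot d(\hat A\omega)=0$. Finally, $\omega'=\omega-\omega_0$ in \eqref{e:EL} gives $r_1=0$.

The inequality holds because $T\ge0$, by Lemma~\ref{l:algebra}.
\end{proof}

\subsection{The volume constraints}

\begin{lemma}\label{l:volume}
Let $\psi$ define a Voronoi partition, and let $Z$ be volume-preserving for it. Then the infimum of $\int_KA(\dv\omega_0,\dv\omega_0)$ over all extensions $\omega_0$ of $Z$ is zero.
\end{lemma}

\begin{proof}
The measure $A$ is carried by the walls, and gives no mass to $\partial K$. Work in the Hilbert space of vector fields with squared norm $\int_KA(G,G)$. Fix an extension $\omega_0$ and let $G=\dv\omega_0$. It suffices to show that $G$ lies in the closure of the fields $\dv\omega$, with $\omega$ compactly supported in the interior of $K$.

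Let $\lambda$ be orthogonal to all those fields. Then the measure $A\lambda$ is a closed $1$-form in the interior of $K$, so $A\lambda=dw$ for a function $w$ of bounded variation. Each $P_i\cap\operatorname{int}K$ is convex and meets no wall. So $w$ has a constant value $w_i$ on it.

We have $\dv G=0$, and $dq(G)=-\partial_c(\omega_{0,ac}\partial_aq)$. The field $\omega_{0,ac}\partial_aq$ is tangent to all the level sets of $q$, and equals $Z$ on $\partial K$. So on $\partial K$ its divergence is that of $Z$ with respect to $\mathcal H^n/|Dq|$. Thus
\[
\int_KA(\lambda,G)=\int_{\partial K}w\,dq(G)\,\frac{d\mathcal H^n}{|Dq|}=-\sum_iw_i\int_{\Omega_i}\dv Z=0 .\qedhere
\]
\end{proof}

\section{Proof of the theorems}

\begin{proof}[Proof of Theorem~\ref{t:stable}]
Let $\psi$ define the partition, and let $Z$ be volume-preserving. Choose $R$ so that $K$ lies in the ball of radius $R$ about the origin. For a standard mollifier $\varrho_\delta$, put
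\[
\psi^\delta(x)=\int\psi(x-h)\varrho_\delta(h)\,dh+\delta\int_{\Sph^n}\int_{-R}^R|e\cdot x-s|\,ds\,de .
\]
On $K$, the second term is a positive multiple of $|x|^2$ plus a constant. So $\psi^\delta$ is smooth there, with positive definite Hessian.

By Sard's theorem, almost all of the piecewise affine functions in these two integrals have faces transverse to $\partial K$. Since $I_\psi$ is linear in $\psi$, we may integrate the inequality of Lemma~\ref{l:boundary}. With Lemma~\ref{l:continuity}, this gives
\[
I_{\psi^\delta}(\omega)\ge-Q_\psi(Z)-o(1)\qquad\text{as }\delta\to0,
\]
for every extension $\omega$ of $Z$. The error term does not depend on $\omega$.

Fix an extension $\omega_0$, and let $\omega$ be the extension that Lemma~\ref{l:solve} provides for $\psi^\delta$. Then
\[
-Q_\psi(Z)\le\int_KD^2\psi^\delta(\dv\omega_0,\dv\omega_0)+o(1).
\]
As $\delta\to0$, the right side tends to $\int_KD^2\psi(\dv\omega_0,\dv\omega_0)$, because $D^2\psi$ gives no mass to $\partial K$. By Lemma~\ref{l:volume}, we can make this integral as small as we wish. Hence $Q_\psi(Z)\ge0$.
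\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:unstable}]
For $\eta>0$ the cluster $\Omega(\eta)$ is spherical Voronoi, so Theorem~\ref{t:stable} shows that $b>0$ in Proposition~\ref{p:sign}. Fix $\eta<0$ so small that $Q(Z_\eta)<0$. Apply Proposition~\ref{p:necklace}, with a neighborhood $O$ of the arcs that omits $p_\infty$ and on whose components $Z_\eta$ is a Killing field. The resulting cluster $\Omega'$ in $\R^3$ is spherical, obeys Plateau's rules, and has connected regions.

The pressure of a bubble with function $m$, relative to the exterior, is $2(m_{v_0}-m)(p_\infty)$, where the functions are evaluated on $\Sph^3$. This is positive, because $m_{v_0}$ is the strict maximum at $p_\infty$.

For short times, the flow of $Z_\eta$ moves rigidly each necklace, together with a neighborhood of it. So the volumes of the beads are constant. The total area and the other volumes of $\Omega'$ differ from those of $\Omega(\eta)$ by constants. Hence $Z_\eta$ is volume-preserving for $\Omega'$, and has the same negative second variation. The cluster $\Omega'$ is unstable.
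\end{proof}

\begin{remark}
For $\eta>0$, the cluster $\Omega'$ is spherical Voronoi and obeys Plateau's rules. It is not M\"obius-flat, since the differences of $m_v$ and $m_\pm$ span all affine functions on $\R^4$. Thus Theorem~\ref{t:stable} goes beyond \cite{MX} even for regular clusters in $\R^3$.
\end{remark}

\end{document}
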